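\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\C{\mathbb{C}}
\newcommand\LL{\mathcal{L}}
\newcommand\eps{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Correlations via a Type II estimate]{Correlations of the von Mangoldt
and higher divisor functions via an elementary Type II estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Matom\"aki, Radziwi{\l}{\l} and Tao proved the expected asymptotics for the
correlations of $\Lambda$ and $d_k$ at scale $X$, and for the Goldbach sum,
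for almost all shifts in a range of length $H \geq X^{8/33+\eps}$, saving any
power of the logarithm. We give a short proof of their theorem, which works
in the wider range $H \geq X^{1/6+\eps}$.

The new ingredient is a mean square bound for bilinear exponential sums over
short intervals, valid whenever neither factor is extremely short. It is
proved with the Cauchy--Schwarz inequality and a divisor sum. Together with
Vaughan's identity it disposes of the minor arcs. Dirichlet $L$-functions are
needed only on the major arcs, where classical estimates suffice.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ and $g$ each be the von Mangoldt function $\Lambda$ or a divisor
function $d_k$ with $k \geq 2$, extended by zero to the non-positive integers.
We consider the sums
\[
 \sum_{X<n\leq 2X} f(n)g(n+h) \qquad\text{and}\qquad
 \sum_n \Lambda(n)\Lambda(N-n)
\]
for most $h$, or most $N$, in an interval of length about $H$.

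To describe their expected values, write $e(x) \coloneqq e^{2\pi i x}$, let
$c_q(h) \coloneqq \sum_{a\,(q),\,(a,q)=1} e(ah/q)$ be the Ramanujan sum, and
define the local densities
\begin{equation}\label{dens}
 p_{\Lambda,q}(x) \coloneqq \frac{\mu(q)}{\phi(q)}, \qquad
 p_{d_k,q}(x) \coloneqq \Res_{s=1}\ x^{s-1}\sum_{n\geq1}\frac{d_k(n)e(an/q)}{n^s},
\end{equation}
where $(a,q)=1$. By Lemma \ref{local} below, the second is a polynomial in
$\log x$ that does not depend on $a$. For $h \neq 0$ the circle method predicts
the main term
\begin{equation}\label{mt}
 \sum_{q\geq1} c_q(h)\int_X^{2X} p_{f,q}(x)p_{g,q}(x)\,dx .
\end{equation}
For $f=g=\Lambda$ this is $\mathfrak S(h)X$, where
\[
 \mathfrak S(h) \coloneqq \sum_{q\geq1}\frac{\mu^2(q)c_q(h)}{\phi^2(q)}
 = \prod_{p\nmid h}\Big(1-\frac1{(p-1)^2}\Big)\prod_{p\mid h}\frac p{p-1}
\]
is the Hardy--Littlewood singular series. For $(f,g)=(d_k,d_l)$ and
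$(f,g)=(\Lambda,d_k)$ it has the form $P_{k,l,h}(\log X)X$ and
$Q_{k,h}(\log X)X$ respectively. These are the polynomials of \cite{mrt}, which
are given by the same series in Section 4 of that paper.

\subsection{Prior results}

Mikawa \cite{mikawa} and Perelli and Pintz \cite{pp} obtained asymptotics for
prime pairs and for the Goldbach sum, for almost all shifts, when
$H\geq X^{1/3+\eps}$. Baier, Browning, Marasingha and Zhao \cite{bbmz} treated
$f=g=d_3$ in the same range. Matom\"aki, Radziwi{\l}{\l} and Tao
\cite[Theorem 1.3]{mrt} reached $H \geq X^{8/33+\eps}$ for all of these sums.
Their minor arc analysis uses stationary phase, Heath-Brown's identity, fourth
moments of $L$-functions (including Jutila's estimate in short intervals),
exponent pairs, and the exponential sum bounds of Robert and Sargos.

More is known for related questions. Evans \cite{evans} reached
$H\geq X^{1/6+\eps}$ when one of the two primes is replaced by a product of two
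primes. For divisor correlations with a much weaker error term, $H$ can be a
power of $\log X$ \cite{mrt2}, and a recent preprint of Walsh \cite{walsh}
obtains the leading term for each fixed shift. Under the generalized Riemann
hypothesis, almost all even integers in an interval of polylogarithmic length
are sums of two primes \cite{kpp}.\footnote{Some preprints of 2026 quote new
results on the zeros of Dirichlet $L$-functions, ranging from a wider zero-free
region (see \cite{walsh}) to the generalized Riemann hypothesis itself (see
\cite{yu}). We have not checked those results, and we do not use them.}

\subsection{New results}

The following is \cite[Theorem 1.3]{mrt} with $1/6$ in place of $8/33$.

\begin{theorem}[Averaged correlations]\label{main}
Fix $A>0$, $0<\eps<1/2$ and $k,l\geq2$. Let $X\geq2$,
$X^{1/6+\eps}\leq H\leq X^{1-\eps}$ and $0\leq h_0\leq X^{1-\eps}$. Apart from
$O(H\log^{-A}X)$ exceptions, the integers $h$ with $|h-h_0|\leq H$ satisfy
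\begin{align}
 \sum_{X<n\leq2X}\Lambda(n)\Lambda(n+h)&=\mathfrak S(h)X+O(X\log^{-A}X),\tag{i}\\
 \sum_{X<n\leq2X}d_k(n)d_l(n+h)&=P_{k,l,h}(\log X)X+O(X\log^{-A}X),\tag{ii}\\
 \sum_{X<n\leq2X}\Lambda(n)d_k(n+h)&=Q_{k,h}(\log X)X+O(X\log^{-A}X).\tag{iii}
\end{align}
Apart from $O(H\log^{-A}X)$ exceptions, the integers $N\in[X,X+H]$ satisfy
\begin{equation}
 \sum_n\Lambda(n)\Lambda(N-n)=\mathfrak S(N)N+O(X\log^{-A}X).\tag{iv}
\end{equation}
The implied constants depend only on $A,\eps,k,l$.
\end{theorem}

We outline the proof. As in \cite{mikawa,pp,mrt}, the problem reduces to the
mean square of $\sum f(n)e(\theta n)$ over intervals of length about $H$, for
one frequency $\theta$ at a time. We approximate $\theta$ by a fraction $a/q$,
allowing $q$ to be almost as large as $H$. Then $e(\theta n)$ may be replaced
by $e(an/q)$ on each interval, so no oscillatory integrals arise.

The main case is a Type II sum $\sum\alpha(m)\beta(n)e(amn/q)$ with
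$m\asymp M$, $n\asymp N$ and $MN\asymp X$. We pass to Dirichlet polynomials,
split $m$ and $n$ into residue classes modulo $q$, and apply Cauchy--Schwarz.
This leaves a product of two sums of squares. At the corresponding point in
\cite[Section 7]{mrt}, one factor is bounded uniformly by the mean value
theorem. That requires $\min(M,N)<H$, and the remaining ``Type $d_3$'' and
``Type $d_4$'' sums are the source of the exponent $8/33$.

Instead, we integrate the two factors together. The integral counts solutions of
\[
 m\equiv m',\quad n\equiv n' \pmod q,\qquad mn-m'n'=O(H).
\]
Since $mn-m'n'=(m-m')n+m'(n-n')$, a typical solution comes from two integers
of size $O(X/q)$ that differ by $O(H/q)$, together with a divisor of each.
Counting these gives, up to logarithms, a saving of
\[
 \frac1q+\frac qH+\frac1M+\frac1N
\]
over the trivial bound (Lemma \ref{typeii}). Neither $M$ nor $N$ has to be
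smaller than $H$, so Vaughan's identity with tiny parameters completes the minor
arcs.

We have not found Lemma \ref{typeii} in the literature. The rest of the
argument is assembled from known ideas. The bilinear inequality in residue
classes is Vinogradov's, and the passage to Dirichlet polynomials is
Gallagher's \cite{gallagher}. The approximant built from Ramanujan sums follows
Heath-Brown \cite{hb}. On the major arcs we use Selberg's method \cite{selberg}
for $\Lambda$, and the Hooley--Huxley contour, as in Ramachandra \cite{ram},
for $d_k$. No result of \cite{mrt} is used.

\begin{remark}
The exponent $1/6$ comes only from the constant $12/5$ in the density estimate
\eqref{huxley}. If that estimate holds with a constant $\kappa\in[2,12/5]$,
even with an extra factor $q^{O(1)}$, then replacing $5/6$ by $2/\kappa$ below
proves Theorem \ref{main} for $H\geq X^{1-2/\kappa+\eps}$. The extension of the
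Guth--Maynard estimate in the preprint \cite[Theorem 1.2]{cgl}, combined with
\cite[Theorem 12.2]{mont} for $\sigma\geq7/8$, allows $\kappa=30/13$ and so
gives the exponent $2/15$. As in \cite{mrt}, Siegel's theorem makes the
constants ineffective when $\Lambda$ is involved.
\end{remark}

\section{Notation and preliminaries}

We assume throughout that $X$ is large, and write $\LL\coloneqq\log X$ and
$e_\theta(n)\coloneqq e(\theta n)$. The letters $f,g$ denote members of
$\{\Lambda,d_2,d_3,\dots\}$, and $k$ is the index of $f$, with $k\coloneqq2$ if
$f=\Lambda$. Implied constants may depend on all fixed parameters. However,
outside Section \ref{major-sec}, the exponent in $\LL^{O(1)}$ depends only on
$f$ and $g$ (or on the divisor bounds assumed).

\subsection{Divisor-bounded functions}

Call $\alpha\colon\N\to\C$ \emph{divisor-bounded} if
$\alpha(n)\ll(d_2(n)\log 2n)^{c}$ for a fixed $c$. This class is closed under
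products and Dirichlet convolution. Its members satisfy
$\alpha(n)\ll_\eta n^\eta$ for all $\eta>0$, and
\begin{equation}\label{div}
 \sum_{n\leq z}|\alpha(n)|\ll z\log^{O(1)}(2z)\qquad(z\geq1).
\end{equation}
By \eqref{div} and Shiu's theorem \cite{shiu}, we also have
\begin{equation}\label{shiu}
 \sum_{y<n\leq y+z}|\alpha(n)|\ll z\LL^{O(1)}
 \qquad(0\leq y\ll X,\ X^\eps\leq z\ll X).
\end{equation}

\subsection{Local densities}

Let $\tau$ denote the Gauss sum. For $(an,q)=1$ we have
\begin{equation}\label{gauss}
 e(an/q)=\frac1{\phi(q)}\sum_{\chi\,(q)}\tau(\overline\chi)\chi(an),
\end{equation}
where $|\tau(\overline\chi)|\leq\phi(q)$, and $\tau(\chi_0)=\mu(q)$ for the
principal character $\chi_0$. Sorting $n$ according to $q_0=(n,q)$, we find for
$(a,q)=1$ that
\begin{equation}\label{Fdef}
 F(s)\coloneqq\sum_{n\geq1}\frac{d_k(n)e(an/q)}{n^s}
 =\sum_{q_0q_1=q}\frac{q_0^{-s}}{\phi(q_1)}\sum_{\chi\,(q_1)}
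 \tau(\overline\chi)\chi(a)L(s,\chi)^kG_{q_0}(s,\chi),
\end{equation}
where
\[
 G_{q_0}(s,\chi)\coloneqq\prod_{p^j\|q_0}\Big(1-\frac{\chi(p)}{p^s}\Big)^k
 \sum_{i\geq0}\frac{d_k(p^{i+j})\chi(p)^i}{p^{is}}.
\]
This product is holomorphic for $\Re s>0$. Since
$d_k(p^{i+j})\leq d_k(p^i)d_k(p^j)$, for $\Re s\geq1/2$ we have
\begin{equation}\label{Gbound}
 |G_{q_0}(s,\chi)|\leq\prod_{p^j\|q_0}6^kd_k(p^j)\ll_\eta q_0^\eta .
\end{equation}

\begin{lemma}\label{local}
The density $p_{f,q}(x)$ is independent of $a$. It is a polynomial in $\log x$
of degree less than $k$, with coefficients $O(q^{-3/4})$. In particular, its
supremum and total variation on $[1/e,3X]$ are $O(q^{-3/4}\LL^{O(1)})$.
\end{lemma}

\begin{proof}
This is clear for $\Lambda$. In \eqref{Fdef} only the principal characters
contribute to the pole at $s=1$, which has order at most $k$. Their terms do
not involve $a$. On the circle $|s-1|=1/8$ these terms sum to
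$O_\eta(q^{-7/8+\eta})$, by \eqref{Gbound}. Cauchy's formula now bounds the
coefficients of the polar part.
\end{proof}

Since $c_q(h)=\sum_{d\mid(q,h)}d\mu(q/d)$, for $h\neq0$ and $R>0$ we have
\begin{equation}\label{tail}
 \sum_{q>R}\frac{|c_q(h)|}{q^{3/2}}
 \leq\sum_{d\mid h}d^{-1/2}\sum_{j>R/d}j^{-3/2}\ll d_2(|h|)R^{-1/2}.
\end{equation}
In particular \eqref{mt} converges absolutely.

\subsection{Short sums and Dirichlet polynomials}

For $1\leq T\leq X$ and $x\leq X$, the interval $I_T(x)\coloneqq(xe^{-1/T},x]$
has length at most $X/T$. For $u\colon\N\to\C$ put
$u[I]\coloneqq\sum_{n\in I}u(n)$, and for a density $p=p_{f,q}$ put
$p[I]\coloneqq\int_Ip(z)\,dz$. For any linear combination $\nu$ of such
objects, define the seminorm
\[
 \|\nu\|_T\coloneqq T\Big(\int_1^X\big|\nu[I_T(x)]\big|^2\,\frac{dx}x\Big)^{1/2}.
\]
It is normalized so that the constant function $1$ has seminorm $\asymp X$. We
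shall use the Fej\'er kernel $K(t)\coloneqq(\sin(t/2)/(t/2))^2$, which
satisfies
\begin{equation}\label{fejer}
 \frac1{2\pi}\int_\R y^{it}K(t/T)\,dt=T\max(0,1-T|\log y|)\qquad(y>0).
\end{equation}

\begin{lemma}\label{basic}
Let $u\colon\N\to\C$ and $1\leq T\leq X$.
\begin{itemize}
\item[(i)] If $J\in\N$ and $JT\leq X$, then $\|u\|_T\leq\|u\|_{JT}$.
\item[(ii)] For $\xi\in\R$,
\[
 \|ue_\xi\|_T\leq\|u\|_T+
 O\Big(\frac{|\xi|X}T\Big(X\sum_{n\leq X}|u(n)|^2\Big)^{1/2}\Big).
\]
\item[(iii)] If $u$ has finite support, then
\[
 \|u\|_T^2\leq\frac1{2\pi}\int_\R\Big|\sum_nu(n)n^{-it}\Big|^2K(t/T)\,dt.
\]
\item[(iv)] For $1\leq y\leq X$,
\[
 \sum_{n\leq y}u(n)=T\int_1^yu[I_T(x)]\,\frac{dx}x
 +O\Big(\frac XT\max_{n\leq X}|u(n)|\Big).
\]
The same holds for a density $p$, with $\int_1^yp$ on the left and
$\sup_{[1/e,X]}|p|$ in the error term.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), split $I_T(x)$ into the intervals $I_{JT}(xe^{-j/(JT)})$ with
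$0\leq j<J$, and use the triangle inequality.

For (ii), note that $e(\xi n)=e(\xi x)+O(|\xi|X/T)$ on $I_T(x)$. This interval
contains at most $2X/T$ integers, so Cauchy--Schwarz gives
$\|\,|u|\,\|_T^2\leq2X\sum_{n\leq X}|u(n)|^2$.

For (iii), extend the $x$-integral to $(0,\infty)$ and open the square. The
result is $T\sum_{n,n'}u(n)\overline{u(n')}\max(0,1-T|\log(n/n')|)$, and
\eqref{fejer} applies.

For (iv), the weight $T\int_1^y1_{z\in I_T(x)}\,dx/x$ lies in $[0,1]$, equals
$1$ for $1\leq z\leq ye^{-1/T}$, and vanishes unless $e^{-1/T}<z\leq y$.
\end{proof}

\section{Applying the circle method}

We begin with a variant of \cite[Proposition 3.1]{mrt} adapted to our seminorm.

\begin{proposition}[Circle method]\label{circle}
Let $1\leq T\leq X$, $H\geq X/T$ and $h_0\in\R$. For $u\colon\N\to\C$ and
$v\colon\Z\to\C$, put
\[
 C(h)\coloneqq T\int_1^X\sum_{n\in I_T(x)}u(n)v(n+h)\,\frac{dx}x .
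\]
Then
\[
 \sum_{|h-h_0|\leq H}|C(h)|^2\leq\LL\,\sup_\theta\|ue_\theta\|_T^2\
 \sup_{1\leq x\leq X}\sum_{|m-x-h_0|\leq2H}|v(m)|^2 .
\]
\end{proposition}

\begin{proof}
Let $V_x(\theta)\coloneqq\sum_{|m-x-h_0|\leq2H}v(m)e(-\theta m)$ and
\[
 \Phi(\theta)\coloneqq T\int_1^X(ue_\theta)[I_T(x)]\,V_x(\theta)\,\frac{dx}x .
\]
If $|h-h_0|\leq H$ and $n\in I_T(x)$, then $m=n+h$ occurs in $V_x$. Hence
$C(h)=\int_0^1\Phi(\theta)e(\theta h)\,d\theta$. By Bessel's inequality and
Cauchy--Schwarz,
\[
 \sum_{|h-h_0|\leq H}|C(h)|^2\leq\int_0^1|\Phi(\theta)|^2\,d\theta
 \leq\sup_\theta\|ue_\theta\|_T^2\int_1^X\int_0^1|V_x(\theta)|^2\,d\theta\,
 \frac{dx}x .
\]
Parseval's identity finishes the proof.
\end{proof}

The next two propositions are proved in Sections \ref{major-sec} and
\ref{minor-sec}.

\begin{proposition}[Major arc estimate]\label{major}
Fix $A,C>0$ and $0<\eps<1/10$. If $q\leq\LL^C$, $(a,q)=1$ and
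$1\leq T\leq X^{5/6-2\eps/3}$, then
\[
 \|fe_{a/q}-p_{f,q}\|_T\ll X\LL^{-A}.
\]
\end{proposition}

\begin{proposition}[Minor arc estimate]\label{minor}
If $T\geq1$, $(a,q)=1$ and $2\leq W\leq q\leq X/(WT)$, then
\[
 \|fe_{a/q}\|_T\ll XW^{-1/(4k)}\LL^{O(1)}.
\]
\end{proposition}

In the rest of this section we deduce Theorem \ref{main} from them. Fix
$0<\eps<1/10$ and $B\geq1$, and set
\[
 R\coloneqq\lfloor\LL^B\rfloor,\qquad T_0\coloneqq X^{5/6-\eps},\qquad
 f^\sharp(n)\coloneqq\sum_{r\leq R}p_{f,r}(n)c_r(n).
\]
By Lemma \ref{local}, $f^\sharp(n)\ll R^2\LL^{O(1)}$ for $n\leq X$.

\begin{proposition}\label{uniform}
Uniformly in $\theta\in\R$, we have
$\|(f-f^\sharp)e_\theta\|_{T_0}\ll XR^{-1/k}\LL^{O(1)}$.
\end{proposition}

\begin{proof}
Put $u\coloneqq f-f^\sharp$, $W\coloneqq R^4$ and $Q\coloneqq X/(WT_0)$. By
Dirichlet's theorem, $\theta=a/q+\xi$ with $(a,q)=1$, $q\leq Q$ and
$|\xi|\leq1/(qQ)$. Take $T\coloneqq T_0$ if $q>W^2$, and $T\coloneqq W^2T_0$
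otherwise. In both cases
\[
 |\xi|X/T\leq1/W\qquad\text{and}\qquad qT\leq X/W .
\]
By Lemma \ref{basic}(i) and (ii),
\[
 \|ue_\theta\|_{T_0}\leq\|ue_\theta\|_T
 \leq\|ue_{a/q}\|_T+O(XR^{-2}\LL^{O(1)}).
\]

The function $f^\sharp e_{a/q}$ is the sum of the terms
$p_{f,r}(n)e((a/q+b/r)n)$ over reduced fractions $b/r$ modulo $1$ with
$r\leq R$. If $a/q+b/r\notin\Z$, then its distance from $\Z$ is at least
$1/(qR)$. By partial summation, the term then sums to $O(qR\LL^{O(1)})$ over
any $I_T(x)$. A term with $a/q+b/r\in\Z$ occurs exactly when $q\leq R$. It is
then unique, and sums to $p_{f,q}[I_T(x)]+O(\LL^{O(1)})$. Therefore
\[
 \|f^\sharp e_{a/q}-1_{q\leq R}\,p_{f,q}\|_T\ll TqR^3\LL^{O(1)}
 \ll XR^{-1}\LL^{O(1)}.
\]

It remains to bound $\|fe_{a/q}-1_{q\leq R}\,p_{f,q}\|_T$. If $q>W^2$, then
Proposition \ref{minor} gives $O(XR^{-1/k}\LL^{O(1)})$. If $q\leq W^2$, we use
Proposition \ref{major}, together with the bound
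$\|p_{f,q}\|_T\ll XR^{-3/4}\LL^{O(1)}$ from Lemma \ref{local} when $q>R$.
\end{proof}

All four parts of the theorem follow from a single estimate.

\begin{proposition}\label{mean}
Fix $A,\eps>0$ and a sign $\pm$. Let $X^{1/6+\eps}\leq H\leq X$ and
$|h_0|\leq X$, and put $J_h\coloneqq\{x\in[1,X]:h\pm x\geq1\}$. Then
\[
 \sum_{\substack{|h-h_0|\leq H\\h\neq0}}\Big|\sum_{n\leq X}f(n)g(h\pm n)
 -\sum_{q\geq1}c_q(h)\int_{J_h}p_{f,q}(x)p_{g,q}(h\pm x)\,dx\Big|
 \ll HX\LL^{-A}.
\]
\end{proposition}

\begin{proof}
We may assume $\eps<1/10$. Apply Proposition \ref{circle} with $T=T_0$,
$u=f-f^\sharp$ and $v(m)=g(\pm m)$, and with $\pm h$, $\pm h_0$ in place of
$h$, $h_0$. By Lemma \ref{basic}(iv),
\[
 C(\pm h)=\sum_{n\leq X}(f-f^\sharp)(n)g(h\pm n)+O(X^{1/2}).
\]
Proposition \ref{uniform}, \eqref{shiu} and Cauchy--Schwarz therefore give
\begin{equation}\label{replace}
 \sum_{|h-h_0|\leq H}\Big|\sum_{n\leq X}(f-f^\sharp)(n)g(h\pm n)\Big|
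 \ll HXR^{-1/k}\LL^{O(1)}.
\end{equation}

Next apply Proposition \ref{major} to $g$, with $3X$ in place of $X$ and
$T=X^{1/2}$. With Lemma \ref{basic}(iv) and Cauchy--Schwarz, it shows that
\[
 \sum_{m\leq y}g(m)e(bm/r)=\int_1^yp_{g,r}(z)\,dz+O(XR^{-3})
\]
for $1\leq y\leq3X$, $r\leq R$ and $(b,r)=1$. If $m=h\pm n$, then
\[
 c_r(n)=c_r(m-h)=\sum_{b\,(r),\,(b,r)=1}e(-bh/r)e(bm/r).
\]
Partial summation in $m$, using Lemma \ref{local}, now yields
\[
 \sum_{n\leq X}f^\sharp(n)g(h\pm n)
 =\sum_{r\leq R}c_r(h)\int_{J_h}p_{f,r}(x)p_{g,r}(h\pm x)\,dx
 +O(XR^{-1}\LL^{O(1)}).
\]
By \eqref{tail}, completing the sum over $r$ costs
$O(d_2(|h|)XR^{-1/2}\LL^{O(1)})$. We sum this over $h$ using \eqref{shiu} and
add \eqref{replace}. The total error is $O(HXR^{-1/k}\LL^{O(1)})$, and it
suffices to take $B$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use Proposition \ref{mean} with $2A$ and $\eps/2$ in place of $A$ and
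$\eps$. For (i)--(iii), take the plus sign, apply the proposition at $2X$ and
at $X$, and subtract. By Markov's inequality, all but $O(H\LL^{-A})$ of the
shifts $h$ are non-zero and satisfy
\[
 \sum_{X<n\leq2X}f(n)g(n+h)
 =\sum_{q\geq1}c_q(h)\int_X^{2X}p_{f,q}(x)p_{g,q}(x+h)\,dx+O(X\LL^{-A}).
\]
Since $|h|\leq2X^{1-\eps}$, we have
$p_{g,q}(x+h)=p_{g,q}(x)+O(q^{-3/4}X^{-\eps}\LL^{O(1)})$ here. By \eqref{tail},
the main term thus differs from \eqref{mt} by $O(X^{1-\eps/2})$.

For (iv), apply the proposition at $2X$ with the minus sign, $f=g=\Lambda$ and
$h_0=X$. For $N\in[X,X+H]$ we have $J_N=[1,N-1]$, so the main term is
$\mathfrak S(N)(N-2)=\mathfrak S(N)N+O(d_2(N))$. Markov's inequality again
gives the claim.
\end{proof}

\section{Major arc estimates}\label{major-sec}

We now prove Proposition \ref{major}. In this section exponents of $\LL$ may
depend on $C$, so factors $q^{O(1)}$ are absorbed into $\LL^{O(1)}$. We write
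$s=\sigma+it$.

Besides textbook material from \cite{davenport}, we need three classical facts.
The first is Huxley's density theorem. Let $N(\sigma,U,\chi)$ count the zeros
$\rho$ of $L(s,\chi)$ with $\Re\rho\geq\sigma$ and $|\Im\rho|\leq U$. Then for
$\eta>0$, $U\geq2$ and $1/2\leq\sigma\leq1$,
\begin{equation}\label{huxley}
 \sum_{r\leq q}\ \sum_{\chi\,(r)\text{ primitive}}N(\sigma,U,\chi)
 \ll_\eta(q^2U)^{(12/5+\eta)(1-\sigma)}\log^{14}(qU);
\end{equation}
see \cite{huxley} and \cite[Theorem 12.2]{mont}, or \cite[Section 1]{kou} for
this formulation. The second follows from the Vinogradov--Korobov zero-free
region \cite[Chapter 9]{ten} and Siegel's theorem: for $\chi$ of modulus at
most $\LL^C$,
\begin{equation}\label{vk}
 L(s,\chi)\neq0\qquad(\sigma>1-\LL^{-3/4},\ |t|\leq X).
\end{equation}
The third is the Vinogradov--Richert bound: for $\chi$ modulo $q$ and
$0<\delta\leq1/2$,
\begin{equation}\label{richert}
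 L(s,\chi)\ll q|t|^{5\delta^{3/2}}\log|t|\qquad(\sigma\geq1-\delta,\ |t|\geq3).
\end{equation}
For $\sigma\leq1$ this follows from the bound for Hurwitz zeta functions in
\cite[Theorem 1]{ford}, and for $\sigma>1$ it is elementary.

Put $U\coloneqq\lfloor X^{5/6-\eps/2}\rfloor$. Let $\mathcal Z$ be the multiset
of zeros $\rho$ of $\prod_{\chi\,(q)}L(s,\chi)$ with $\Re\rho>0$ and
$|\Im\rho|\leq U+3$. It has $O(\LL^{O(1)})$ elements in each horizontal strip
of height one. By this fact for $\sigma<1/2$, and by \eqref{huxley} with
$\eta=\eps/2$ otherwise,
\begin{equation}\label{count}
 \#\{\rho\in\mathcal Z:\Re\rho\geq\sigma\}
 \ll X^{(2-\eps/2)(1-\sigma)}\LL^{O(1)}\qquad(0\leq\sigma\leq1).
\end{equation}

Write $\nu\coloneqq fe_{a/q}-p_{f,q}$. For both kinds of $f$ we shall express
$\nu[I_T(x)]$, up to an error $O(X^{1+\eps/12}/U)$, in the form
\[
 E(x)\coloneqq\int x^s\,\frac{1-e^{-s/T}}s\,d\lambda(s),
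\]
where $\lambda$ is a complex measure on $\{0<\sigma<1,\ |t|\leq U\}$. The error
contributes $O(X^{1-\eps/12}\LL)$ to $\|\nu\|_T$, which is acceptable.

Suppose that $|\lambda|$ gives mass at most $D$ to each horizontal strip of
height one. Then
\begin{equation}\label{ms}
 T^2\int_1^X|E(x)|^2\,\frac{dx}x\ll D\LL^2\int X^{2\sigma}\,d|\lambda|(s).
\end{equation}
To see this, open the square, use $|(1-e^{-s/T})/s|\leq1/T$ and
\[
 \int_1^Xx^{s+\overline{s'}}\,\frac{dx}x
 \ll\LL\,\frac{X^{2\sigma}+X^{2\sigma'}}{1+|t-t'|},
\]
and note that $\int(1+|t-t'|)^{-1}\,d|\lambda|(s')\ll D\LL$.

\subsection{The von Mangoldt function}

The range $x\leq6$ contributes $O(T)$ to $\|\nu\|_T$ and may be ignored. For
$6\leq x\leq X$ and $\chi$ modulo $q$, the truncated explicit formula
\cite[Chapters 17, 19]{davenport} gives
\[
 (\Lambda\chi)[I_T(x)]=1_{\chi=\chi_0}|I_T(x)|
 -\sum_{|\Im\rho|\leq U}x^\rho\,\frac{1-e^{-\rho/T}}\rho+O(X\LL^2/U),
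\]
where $\rho$ runs over the zeros of $L(s,\chi)$ with $\Re\rho>0$. Insert this
into \eqref{gauss}, noting that the $n$ with $(n,q)>1$ contribute $O(\LL^2)$.
We obtain the required form, with $\lambda$ a sum of point masses of modulus at
most $1$ at elements of $\mathcal Z$. Thus $D\ll\LL^{O(1)}$. Split the range of
$\Re\rho$ into intervals of length $1/\LL$. Then \eqref{vk} and \eqref{count}
give
\[
 \sum_{\rho\in\mathcal Z}X^{2\Re\rho}
 \ll\LL^{O(1)}\max_{\sigma\leq1-\LL^{-3/4}}X^{2-\eps(1-\sigma)/2}
 \ll X^2\LL^{O(1)}\exp(-\eps\LL^{1/4}/2).
\]
By \eqref{ms}, this proves Proposition \ref{major} for $\Lambda$.

\subsection{The divisor functions}

Fix $\delta>0$, small in terms of $k$ and $\eps$, and put
$\eta\coloneqq\delta^{3/2}$. The constants in exponents $O(\eta)$ below depend
only on $k$. For each integer $j\in[-U,U)$ define
\[
 b_j\coloneqq\max\big(\{1/2\}\cup
 \{\Re\rho:\rho\in\mathcal Z,\ |\Im\rho-j|\leq3\}\big),\qquad
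 \sigma_j\coloneqq\min(b_j+\eta,1-\delta).
\]
Let $\Omega$ be the union of the rectangles $\sigma_j\leq\sigma\leq1+1/\LL$,
$j\leq t\leq j+1$. We claim that the function \eqref{Fdef} satisfies
\begin{equation}\label{Fbound}
 F(s)\ll X^{O(\eta)}\qquad(s\in\Omega,\ |s-1|\geq\delta).
\end{equation}

By \eqref{Gbound}, it suffices to prove this for $L(s,\chi)$, where the modulus
of $\chi$ divides $q$. For $|t|\leq10$ we have $L(s,\chi)\ll q$, and for
$|t|>10$, $\sigma\geq1-\delta$ we use \eqref{richert}. In the remaining case
$|t|>10$ and $b_j+\eta\leq\sigma<1$, where $j\leq t\leq j+1$. In the open disc
with centre $2+it$ and radius $2-b_j$, the function $L(z,\chi)$ is holomorphic,
non-zero and $O(q|z|)$. The Borel--Carath\'eodory theorem gives
$\log L(z,\chi)\ll\LL$ on the concentric circle of radius $2-b_j-\eta/2$, while
$\log L(z,\chi)\ll1$ on the circle of radius $1/2$. By Hadamard's three circles
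theorem, $\log L(s,\chi)\ll\LL^{1-c}$ for some $c=c(\eta)>0$. This proves
\eqref{Fbound}.

By the truncated Perron formula, for $1\leq x\leq X$,
\[
 (d_ke_{a/q})[I_T(x)]=\frac1{2\pi i}\int_{1+1/\LL-iU}^{1+1/\LL+iU}
 F(s)x^s\,\frac{1-e^{-s/T}}s\,ds+O(X^{1+\eta}/U).
\]
Move the contour across $\Omega$. Since
$x^s(1-e^{-s/T})/s=\int_{I_T(x)}z^{s-1}\,dz$, the residue at $s=1$ is
$p_{d_k,q}[I_T(x)]$. By \eqref{Fbound}, the top and bottom edges contribute
$O(X^{1+O(\eta)}/U)$. What remains is $E(x)$ with $d\lambda=F(s)\,ds/(2\pi i)$
on the left boundary of $\Omega$. This boundary is a staircase, made of
vertical segments at the abscissae $\sigma_j$ and the horizontal segments
joining them. Hence
\[
 D\ll X^{O(\eta)}\qquad\text{and}\qquad
 \int X^{2\sigma}\,d|\lambda|\ll X^{O(\eta)}\sum_jX^{2\sigma_j}.
\]
The number of $j$ with $\sigma_j\geq\sigma$ is
$O(X^{(2-\eps/2)(1-\sigma)+O(\eta)})$. This follows from \eqref{count} if
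$\sigma>1/2+\eta$, and from the trivial bound $2U$ otherwise. As
$\sigma_j\leq1-\delta$ for all $j$, the right side of \eqref{ms} is
\[
 \ll X^{O(\eta)}\max_{\sigma\leq1-\delta}X^{2-\eps(1-\sigma)/2}
 =X^{2-\eps\delta/2+O(\delta^{3/2})}.
\]
For small $\delta$ this saves a power of $X$, and Proposition \ref{major}
follows.

\section{Minor arc estimates}\label{minor-sec}

\subsection{Type II sums}

The following lemma is the heart of the argument.

\begin{lemma}[Type II estimate]\label{typeii}
Let $\alpha,\beta$ be divisor-bounded and supported on $[1,M]$ and $[1,N]$
respectively, where $M,N\geq1$ and $MN\leq2X$. If $(a,q)=1$, $T\geq1$ and
$qT\leq X$, then
\[
 \|(\alpha*\beta)e_{a/q}\|_T^2
 \ll X^2\Big(\frac1q+\frac{qT}X+\frac{M+N}X\Big)\LL^{O(1)}.
\]
\end{lemma}

\begin{proof}
For residue classes $r,s$ modulo $q$, put
\[
 A_r(t)\coloneqq\sum_{m\equiv r\,(q)}\alpha(m)m^{-it},\qquad
 B_s(t)\coloneqq\sum_{n\equiv s\,(q)}\beta(n)n^{-it}.
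\]
The matrix $(q^{-1/2}e(ars/q))_{r,s}$ is unitary, so
\begin{align*}
 \Big|\sum_{m,n}\alpha(m)\beta(n)e(amn/q)(mn)^{-it}\Big|^2
 &=\Big|\sum_{r,s}e(ars/q)A_r(t)B_s(t)\Big|^2\\
 &\leq q\sum_r|A_r(t)|^2\sum_s|B_s(t)|^2 .
\end{align*}
Insert this into Lemma \ref{basic}(iii), open both squares, and integrate using
\eqref{fejer}. We get
\begin{equation}\label{quad}
 \|(\alpha*\beta)e_{a/q}\|_T^2
 \leq qT\sum|\alpha(m)\beta(n)\alpha(m')\beta(n')|,
\end{equation}
where the sum is over $m,m'\leq M$ and $n,n'\leq N$ with
\[
 m\equiv m',\quad n\equiv n'\pmod q,\qquad|mn-m'n'|\leq2X/T .
\]
These conditions are symmetric under $(m,n)\leftrightarrow(m',n')$. By the
arithmetic-geometric mean inequality, we may therefore replace the summand by
$|\alpha(m')|^2|\beta(n)|^2$.

Define the integers
\[
 y\coloneqq\frac{m-m'}q\,n,\qquad z\coloneqq\frac{n-n'}q\,m' .
\]
Then $n\mid y$ and $m'\mid z$, and $(n,m',y,z)$ determines $(m,n,m',n')$.
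Moreover $|y|,|z|\leq2X/q$ and $q(y+z)=mn-m'n'$, so that
$|y+z|\leq\Delta\coloneqq2X/(qT)$. Note that $\Delta\geq1$. The sum in
\eqref{quad} is thus at most
\[
 \sum_{\substack{|y|,|z|\leq2X/q\\|y+z|\leq\Delta}}w_\beta(y)w_\alpha(z),
 \qquad\text{where}\quad
 w_\gamma(y)\coloneqq\sum_{d\geq1,\ d\mid y}|\gamma(d)|^2 .
\]
The functions $w_\alpha,w_\beta$ are even, and are divisor-bounded on $\N$. By
\eqref{div}, $w_\alpha(0)\ll M\LL^{O(1)}$ and $w_\beta(0)\ll N\LL^{O(1)}$. We
distinguish three cases, using \eqref{div} in each.
\begin{itemize}
\item The term $y=z=0$ contributes $O(X\LL^{O(1)})$.
\item If exactly one of $y,z$ is zero, then the other has modulus at most
$\Delta$. These terms contribute $O((M+N)\Delta\LL^{O(1)})$.
\item If $yz\neq0$, we use
$w_\beta(y)w_\alpha(z)\leq w_\beta(y)^2+w_\alpha(z)^2$. Each variable
determines the other up to $O(\Delta)$ choices, so these terms contribute
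$O(\Delta(X/q)\LL^{O(1)})$.
\end{itemize}
Multiplying by $qT$ gives $O((qTX+X(M+N)+X^2/q)\LL^{O(1)})$, as claimed.
\end{proof}

\subsection{Proof of Proposition \ref{minor}}

Let $V\coloneqq W^{1/(2k)}$. For an arithmetic function $\gamma$, write
$\gamma_\leq$ and $\gamma_>$ for its restrictions to $n\leq V$ and $n>V$.
Vaughan's identity \cite{vaughan} reads
\[
 \Lambda=\Lambda_\leq+\mu_\leq*\log-(\mu_\leq*\Lambda_\leq)*1
 +\mu_>*(\Lambda_>*1).
\]
Expanding $d_k=(1_\leq+1_>)^{*k}$, and writing $1_>=1-1_\leq$ in the term that
is linear in $1_>$, we have similarly
\[
 d_k=(1-k)1_\leq^{*k}+k1_\leq^{*(k-1)}*1
 +1_>*\sum_{j=2}^k\binom kj1_\leq^{*(k-j)}*1_>^{*(j-1)}.
\]
So $f$ is a sum of $O(1)$ functions of the following two kinds, with
$\alpha,\beta$ divisor-bounded uniformly in $V$.

\smallskip
\emph{Type I: $\alpha$, $\alpha*1$ or $\alpha*\log$, with $\alpha$ supported on
$[1,V^k]$.} For $m\leq V^k=W^{1/2}<q$, the distance from $am/q$ to $\Z$ is at
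least $1/q$. Hence $e(amn/q)$ and $e(amn/q)\log n$ sum to $O(q\LL)$ when $n$
runs over any subinterval of $[1,X]$. After twisting by $e_{a/q}$, a Type I
function therefore sums to $O(W^{1/2}q\LL^{O(1)})$ over each $I_T(x)$. Its
seminorm is
\[
 \ll TqW^{1/2}\LL^{O(1)}\ll XW^{-1/2}\LL^{O(1)}.
\]

\emph{Type II: $\alpha*\beta$, with $\alpha$ and $\beta$ vanishing on $[1,V]$.}
The seminorm depends only on the values on $[1,X]$. There $\alpha*\beta$ is the
sum of the $O(\LL)$ functions
\[
 (\alpha1_{(M/2,M]})*(\beta1_{[1,2X/M]}),\qquad
 M=2V,4V,8V,\dots,\quad M\leq2X/V .
\]
In each of these, both $M$ and $N=2X/M$ are at most $2X/V$. By Lemma
\ref{typeii},
\[
 \|(\alpha*\beta)e_{a/q}\|_T\ll X\Big(\frac1W+\frac1V\Big)^{1/2}\LL^{O(1)}
 \ll XW^{-1/(4k)}\LL^{O(1)}.
\]
This proves Proposition \ref{minor}, and with it Theorem \ref{main}. \qed

\end{document}
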